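\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_{\ell}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\DM}{\operatorname{DM}_{\mathrm{gm}}}
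\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Kb}{\operatorname{K}^{\mathrm{b}}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Lat}{\mathsf{Lat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cg}{\operatorname{Cg}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cat}[1]{\mathcal{#1}}

\title{The motivic zeta function is irrational over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Denef and Loeser conjectured that Kapranov's zeta function of a variety
is rational once the affine line is inverted in the Grothendieck ring.
Larsen and Lunts gave a counterexample over $\QQ$ by an arithmetic
method. We show that the conjecture fails over every field, including
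$\CC$ and $\overline{\FF}_p$: the zeta function of a smooth projective
variety is irrational as soon as its even cohomology is non-Tate.
For the proof, we use the monoidal weight complex functor to attach a
complex of graded $\ell$-adic lattices to every variety, and we find a
congruence in the complex attached to the $\ell$-th symmetric power.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Kap}, Kapranov attached to a quasi-projective variety $X$ over
a field $k$ the series
\[
  \zeta_X(t)=\sum_{n\geq0}[\Sym^nX]\,t^n
\]
with coefficients in the Grothendieck ring of varieties $K_0(\Var_k)$.
He proved that it is rational for a smooth projective curve with a
rational point, and asked about higher dimensions. Larsen and Lunts
\cite{LL03,LL04} showed that it is irrational for complex surfaces of
nonnegative Kodaira dimension. Their invariant kills the class $\LL$ of
the affine line, so it says nothing about the ring
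$\cat{M}_k=K_0(\Var_k)[\LL^{-1}]$ used in motivic integration.
Denef and Loeser \cite[Conjecture~7.5.1]{DL} conjectured that $\zeta_X$
is always rational over $\cat{M}_k$. This means that $B(t)\zeta_X(t)$
is a polynomial for some $B\in\cat{M}_k[t]$ with $B(0)=1$.
In \cite{LL20}, Larsen and Lunts disproved this for $k=\QQ$ with a K3
surface. They use Galois representations modulo $\ell$, which become
trivial over a finite extension, so their method does not apply to an
algebraically closed field. To our knowledge, the problem has remained
open over $\CC$ and in positive characteristic.

Our main result is Theorem~\ref{main}. It says that if the even
cohomology of $X$ is non-Tate (see Definition~\ref{nontate}), then no
finitely generated subring of $\cat{M}_k$ contains all the classes
$[\Sym^nX]$. It has the following consequence:

\begin{theorem*}
Over every field $k$ there is an abelian surface whose zeta function is
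irrational over $\cat{M}_k$. If $k$ has characteristic zero, then
$\zeta_X$ is irrational over $\cat{M}_k$ for every geometrically
connected smooth projective variety $X$ that has a nonzero Hodge number
$h^{a,b}$ with $a\neq b$ and $a+b$ even. This includes every such
surface with $p_g>0$.
\end{theorem*}

We note that the zeta function of an abelian surface is rational over
the Grothendieck ring of Chow motives with rational coefficients
\cite{And}. So the obstruction we find is an integral one.

The method rests on Aoki's theorem \cite{Aok} that the weight complex
functor is symmetric monoidal. By that theorem, any additive monoidal
functor on Chow motives, even one that destroys exact sequences,
prolongs to an exact monoidal functor on all motives. We apply this to
$\ell$-adic cohomology modulo torsion, together with the decomposition
of its rationalization by Frobenius eigenvalues. For a fixed variety
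and large $\ell$, the decomposition is integral. For $\Sym^\ell X$ it is
not. The reason is that the Steenrod powers of two dual classes on $X$
are integral on the free part of $X^\ell/(\ZZ/\ell)$ but have
intersection number $1/\ell$. On Grothendieck groups, the weight
complex goes back to Gillet and Soul\'e \cite{GS}. We need the functor
itself, because we reach the motive of $\Sym^\ell X$ only as a retract.

Several other ideas are borrowed. Letting $\ell$ grow and looking at
the $\ell$-th symmetric power in a split Grothendieck ring is the
strategy of \cite{LL20}. Integral cohomology was used as a motivic
measure by Ekedahl \cite{Eke} and Efimov \cite{Efi}. Congruence modules
come from the theory of modular forms \cite{Hid}. The blowup in
Lemma~\ref{blowup} is a global form of the first step of Fujiki's
resolution \cite{Fuj}, and Lemma~\ref{cover} adapts a covering trick of
Kresch and Vistoli \cite{KV}.

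\subsection*{Outline}

Section~\ref{s:prelim} collects the facts on motives that we use and
shows that certain singular quotients have Chow motives.
Section~\ref{s:lat} introduces graded lattices and constructs the
lattice complex of a motive. In Section~\ref{s:main} we compute enough
of the lattice complex of $\Sym^\ell X$ to deduce the main theorem.

\section{Preliminaries from the theory of motives}\label{s:prelim}

In this section $k$ is an algebraically closed field of exponential
characteristic $p$, and $\ell\neq p$ is a prime. The coefficient ring
$\Lambda$ is $\ZZ[1/p]$ or $\ZZ_{(\ell)}$.

\subsection{Motives and weight complexes}

We write $\DM(k;\Lambda)$ for the stable symmetric monoidal
$\infty$-category of geometric motives. Every variety $V$ has a motive
$M(V)$ and a motive with compact support $M^c(V)$ in it, and they agree
when $V$ is proper. For the following standard facts, see
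\cite{Voe,Kel,CD15}, and \cite{SV} for transfers.

\begin{proposition}\label{motives}
The following hold:
\begin{enumerate}
\item We have $M^c(V\times V')\simeq M^c(V)\otimes M^c(V')$. For a
closed subvariety $F\subset V$, there is a cofiber sequence
$M^c(F)\to M^c(V)\to M^c(V\setminus F)$.
\item Let $Z\to Q$ be a proper morphism that is an isomorphism outside
a closed subvariety $F\subset Q$ with preimage $E$. Then there is a
cofiber sequence $M(E)\to M(Z)\oplus M(F)\to M(Q)$.
\item A finite surjection $f\colon V'\to V$ of irreducible normal
varieties has a transfer $f^{\mathrm t}\colon M(V)\to M(V')$ with
$M(f)\circ f^{\mathrm t}=\deg f$. If $f$ is the quotient by a finite
group $G$ acting faithfully, then
$f^{\mathrm t}\circ M(f)=\sum_{g\in G}M(g)$.
\end{enumerate}
\end{proposition}

The category $\DM(k;\Lambda)$ has a bounded weight structure whose heart
consists of the \emph{Chow motives}, that is, the retracts of
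$M(V)(n)[2n]$ with $V$ smooth and projective \cite{Bon10,Bon11}.
In particular, the classes of Chow motives generate
$K_0(\DM(k;\Lambda))$. We write $\Chow(k;\Lambda)$ for the homotopy
category of the heart. The heart contains the unit and is closed under
tensor products, so \cite[Corollary~4.5]{Aok} applies:

\begin{proposition}[Aoki]\label{aoki}
There is an exact symmetric monoidal functor
\[
  \wt\colon\DM(k;\Lambda)\to\Kb(\Chow(k;\Lambda))
\]
whose restriction to the heart is the canonical functor to complexes
concentrated in degree zero.
\end{proposition}

We also use the $\ell$-adic realization \cite[Section~7.2]{CD16}.
It is a contravariant exact symmetric monoidal functor from
$\DM(k;\Lambda)$ to perfect complexes over $\ZZ_\ell$, and it sends
$M(V)$ to $\mathrm{R}\Gamma(V;\ZZ_\ell)$ naturally in $V$. We write
$H^*(N;\ZZ_\ell)$ for the cohomology of the realization of a motive $N$.
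If $k$ is the algebraic closure of $K$, then every object and morphism
of $\DM(k;\Lambda)$ descends to a finite extension of $K$, and the
realization is equivariant for the Galois group of that extension.

\subsection{Quotients by the multiplicative group}

\begin{definition}
Let $B$ be an irreducible projective variety and $\cat{R}$ a finitely
generated nonnegatively graded $\cat{O}_B$-algebra with
$\cat{R}_0=\cat{O}_B$. Put
$W=\Spec_B\cat{R}\setminus V(\cat{R}_{>0})$. We call $\cat{R}$
\emph{$\ell$-regular} if $W$ is smooth and connected, the stabilizers of
$\Gm$ on $W$ are group schemes $\mu_j$ with $j$ prime to $\ell$, and the
generic stabilizer is trivial.
\end{definition}

\begin{lemma}\label{cover}
Let $\cat{R}$ be $\ell$-regular and $Z=\Proj_B\cat{R}$. Then $M(Z)$ is a
Chow motive in $\DM(k;\ZZ_{(\ell)})$, and the map
$H^*(Z;\ZZ_\ell)\to H^*([W/\Gm];\ZZ_\ell)$ is an isomorphism.
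\end{lemma}

\begin{proof}
The second claim follows from proper base change for the coarse moduli
map $[W/\Gm]\to Z$, since $B\mu_j$ is $\ZZ_\ell$-acyclic for $j$ prime
to $\ell$. For the first claim, note that $Z$ is normal. By
Proposition~\ref{motives}~(3), it suffices to find a smooth projective
variety with a finite surjection onto $Z$ of degree prime to $\ell$.

Replacing $\cat{R}_n$ by $\cat{R}_n\otimes\cat{L}^n$ for a line bundle
$\cat{L}$ on $B$ changes neither $Z$ nor the hypothesis. Taking
$\cat{L}$ sufficiently ample, we may assume that $W$ is the complement
of the vertex in $\Spec R$, where $R$ is a finitely generated graded
domain with $R_0=k$. Choose $n>\dim Z$ and let
$P=\Proj R[u_1,\dots,u_n]$, where each $u_j$ has degree one. The variety
$P$ has dimension $\dim Z+n$. It contains $V(u_1,\dots,u_n)\simeq Z$ and
$V(R_{>0})\simeq\PP^{n-1}$. The complement of these two subvarieties is
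the free quotient $(W\times(\AA^n\setminus0))/\Gm$, which is smooth.

Let $m$ be the least common multiple of the orders of the stabilizers.
Then $\cat{O}_P(m)$ is an ample line bundle, so $\cat{O}_P(N)$ is very
ample for some multiple $N$ of $m$ that is prime to $\ell$. Let $Z'$ be
the intersection of $n$ general members of its linear system. It misses
the two subvarieties above, as they have dimension less than $n$. Hence
it is smooth by Bertini's theorem. The projection
$P\setminus\PP^{n-1}\to Z$ is affine, so $Z'\to Z$ is finite. The generic
fiber of the projection is $\AA^n$, in which $Z'$ is cut out by $n$
equations of degree $N$ with no common zero at infinity. Thus $Z'\to Z$
has degree $N^n$, and some component of $Z'$ has degree prime to $\ell$.
\end{proof}

\section{Graded lattices}\label{s:lat}

\subsection{Lattices and their defects}

Let $\Zl$ be the valuation ring of $\Ql$, with valuation $v$. Let
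$\Gamma$ be the quotient of $\Ql^\times$ by its roots of unity. This is
a uniquely divisible group, which we write multiplicatively. Since it is
torsion-free, the group ring $\RR[\Gamma]$ is a domain.

Finitely presented torsion $\Zl$-modules form an abelian category. Each
of them is a finite sum $\bigoplus_j\Zl/a_j$, and we call
$\sum_jv(a_j)$ its \emph{length}. The length is additive in short exact
sequences and positive on nonzero modules.

\begin{definition}
A \emph{graded lattice} is a finite free $\Zl$-module $L$ together with
a decomposition $L\otimes\Ql=\bigoplus_{\gamma\in\Gamma}L_\gamma$.
We call $\gamma$ the \emph{type} of the elements of $L_\gamma$, and we
say that $\gamma$ \emph{occurs} in $L$ if $L_\gamma\neq0$. Morphisms are
$\Zl$-linear maps that preserve types. We write $\Lat$ for the resulting
additive monoidal category.
\end{definition}

\begin{definition}
Let $L$ be a graded lattice. Put $L_\gamma^-=L\cap L_\gamma$, and let
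$L_\gamma^+$ be the image of $L$ under the projection to $L_\gamma$.
The \emph{congruence module} of $L$ at $\gamma$ is
$\Cg_\gamma(L)=L_\gamma^+/L_\gamma^-$. We call $L$ \emph{split} if all
its congruence modules vanish, or equivalently if all the projections
preserve $L$.
\end{definition}

Both $L_\gamma^-$ and $L_\gamma^+$ are finite free modules spanning
$L_\gamma$, so $\Cg_\gamma(L)$ is finitely presented and torsion.
The four constructions $L_\gamma$, $L_\gamma^\pm$ and $\Cg_\gamma(L)$
are additive functors of $L$. We apply them termwise to objects of
$\Kb(\Lat)$.

Let $K_0(\Lat)$ be the split Grothendieck ring, which is also
$K_0(\Kb(\Lat))$. A split lattice is a sum of lattices of rank one, and
these are classified by their types. So the split lattices span a
subring $\ZZ[\Gamma]\subset K_0(\Lat)$.

\begin{definition}
The \emph{defect} is the additive map
\[
  \delta\colon K_0(\Lat)\to\RR[\Gamma],\qquad
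  [L]\mapsto\sum_{\gamma\in\Gamma}\len(\Cg_\gamma(L))\cdot\gamma.
\]
We write $\delta_\gamma$ for the coefficient of $\gamma$.
\end{definition}

\begin{lemma}\label{defect}
The following hold:
\begin{enumerate}
\item The map $\delta$ is $\ZZ[\Gamma]$-linear and vanishes on
$\ZZ[\Gamma]$.
\item For $C\in\Kb(\Lat)$, we have
$\delta_\gamma([C])=\sum_j(-1)^j\len H^j(\Cg_\gamma(C))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tensoring with a lattice of rank one only translates the types, which
gives (1). Part (2) is the additivity of length.
\end{proof}

\subsection{Lattice complex}

Let $K$ be a field with algebraic closure $k$, and fix
$\sigma\in\Aut(k/K)$. We take $\Lambda=\ZZ_{(\ell)}$.

Let $N$ be a motive over $k$. For sufficiently divisible $m$, the
element $\sigma^m$ acts on $H^*(N;\Ql)$. We declare the generalized
eigenspace with eigenvalue $a$ to have type $[a]^{1/m}\in\Gamma$. This
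grading does not depend on $m$. It is preserved by all morphisms of
motives, since each of them commutes with a power of $\sigma$. It is
also compatible with cup products and with the K\"unneth isomorphism.
We write $\kappa$ for the type of $H^2(\PP^1;\Ql)$, so that a Tate twist
multiplies types by a power of $\kappa$.

For a Chow motive $N$, we put
\[
  H(N)=H^*(N;\Zl)/\text{torsion}.
\]
The Tor terms in the K\"unneth formula are torsion, so
$H\colon\Chow(k;\Lambda)^\op\to\Lat$ is an additive monoidal functor.

\begin{definition}
The \emph{lattice complex} functor is the composition
\[
  C\colon\DM(k;\Lambda)^\op\xrightarrow{\ \wt\ }
  \Kb(\Chow(k;\Lambda))^\op\xrightarrow{\ H\ }\Kb(\Lat).
\]
For a projective variety $V$, we abbreviate $C(M(V))$ to $C(V)$.
If $M(V)$ is a Chow motive, we also abbreviate $H(M(V))$ to $H(V)$.
\end{definition}

\begin{proposition}\label{measure}
The functor $C$ is exact and monoidal, and it agrees with $H$ on Chow
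motives. The assignment $[V]\mapsto[C(M^c(V))]$ defines a ring
homomorphism $\nu\colon K_0(\Var_k)\to K_0(\Lat)$ with
$\nu(\LL)=\kappa$.
\end{proposition}

\begin{proof}
Combine Proposition~\ref{aoki} with Proposition~\ref{motives}~(1).
\end{proof}

\section{Main theorem}\label{s:main}

We first make the hypothesis on $X$ precise.

\begin{definition}\label{nontate}
Let $X$ be a geometrically connected smooth projective variety over a
field $k$. We say that its \emph{even cohomology is non-Tate} if $X$ has
a smooth projective model over a finitely generated subring $A\subset k$
for which the following closed points $s$ are dense in $\Spec A$: if
$\FF_q$ is the residue field of $s$, then the geometric Frobenius has an
eigenvalue $a$ on some $H^{2i}(X_{\bar s})$ such that $a/q^i$ is not a
root of unity.
\end{definition}

By \cite{Del}, these eigenvalues are algebraic integers of absolute
value $q^i$ that do not depend on the auxiliary prime. By Chevalley's
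theorem, the condition persists when $A$ is enlarged.

\begin{example}\label{ex:p}
Let $k$ have characteristic $p>0$, and let $X$ be the base change of the
square of an ordinary elliptic curve over $\FF_p$. Then the even
cohomology of $X$ is non-Tate, because the square of the unit root is an
eigenvalue on $H^2$.
\end{example}

\begin{example}\label{ex:0}
Let $k$ have characteristic zero, and suppose that $h^{a,b}(X)\neq0$
with $a\neq b$ and $a+b=2i$. Then the even cohomology of $X$ is non-Tate.

Indeed, suppose not. Fix a prime $r$. Then $X$ has a model over a normal
ring $A$ containing $1/r$ such that all Frobenius elements act on
$H^{2i}(X_{\bar k};\QQ_r(i))$ with roots of unity as eigenvalues. These
have bounded degree over $\QQ$, hence bounded order. By the Chebotarev
density theorem \cite{Ser}, all elements of $\pi_1(\Spec A)$ have roots
of unity as eigenvalues, so an open subgroup acts unipotently. Now
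specialize to a closed point of $\Spec(A\otimes\QQ)$. All Hodge--Tate
weights of $H^{2i}(i)$ are then zero, which contradicts the Hodge--Tate
decomposition \cite{Fal}.
\end{example}

Until the end of the proof of Proposition~\ref{key}, we work in the
setting of Section~\ref{s:lat}, with $\ell$ odd. Let $X$ be a connected
smooth projective variety of dimension $d>0$ over $k$. Put $Y=X^\ell$,
and let $G=\ZZ/\ell$ act on it by cyclic permutations. We have quotient
maps
\[
  Y\xrightarrow{\ \pi\ }Q=Y/G\xrightarrow{\ f\ }S=\Sym^\ell X .
\]
We write $\Delta\simeq X$ for the small diagonal and also for its image
in $Q$. The map $\pi$ is a $G$-torsor over $U=Q\setminus\Delta$.

\begin{lemma}\label{blowup}
There are an irreducible projective variety $Z$ and a morphism
$\rho\colon Z\to Q$ which is an isomorphism over $U$, such that $Z$ and
$E=\rho^{-1}(\Delta)_{\mathrm{red}}$ satisfy the following:
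\begin{enumerate}
\item The motives $M(Z)$ and $M(E)$ are Chow motives.
\item With coefficients in $\ZZ_\ell$, there is a long exact sequence
\[
  \cdots\to H^{n-2}(E)(-1)\to H^n(Z)\to H^n(U)\to H^{n-1}(E)(-1)\to\cdots.
\]
\item $H^*(E;\ZZ_\ell)$ is a direct sum of shifted Tate twists of
$H^*(X;\ZZ_\ell)$.
\end{enumerate}
The maps in (2) and (3) preserve types.
\end{lemma}

\begin{proof}
Fix an isomorphism $\chi\colon G\to\mu_\ell(k)$, and write
$\pi_*\cat{O}_Y=\bigoplus_{j\in\ZZ/\ell}\cat{A}_j$, where $G$ acts on
$\cat{A}_j$ by $\chi^j$. For $n\in\ZZ$, let $I_n$ be the ideal generated
by the products $f_1\cdots f_r$ with $r\geq0$, $f_e\in\cat{A}_{j_e}$,
$1\leq j_e\leq\ell-1$ and $\sum_ej_e\geq n$. Outside $\Delta$, these are
all the unit ideal.

We describe $I_n$ near a point of $\Delta$. Put $c=d(\ell-1)$. The
normal bundle of $\Delta$ contains each nontrivial character of $G$ with
multiplicity $d$. So the ideal of $\Delta$ is locally generated by
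eigenfunctions $z_1,\dots,z_c$ that define a smooth map to $\AA^c$. Give
$z_e$ the weight $w_e\in\{1,\dots,\ell-1\}$ for which
$z_e\in\cat{A}_{w_e}$. For $1\leq j\leq\ell-1$, a section of $\cat{A}_j$
vanishes on $\Delta$, so it has the form $\sum_ez_eg_e$ with
$g_e\in\cat{A}_{j-w_e}$. By induction on $j$, it lies in the ideal
generated by the monomials in $z$ of weight at least $j$. Hence $I_n$ is
generated by the monomials of weight at least $n$.

Consider the weighted deformation to the normal cone
\[
  D=\Spec\bigoplus_{n\in\ZZ}I_ns^{-n},
\]
with $\Gm$ acting on the $n$-th summand with weight $n$. Locally, $D$ is
the pullback of $Y\to\AA^c$ along the map
$(z',s)\mapsto(s^{w_e}z'_e)_e$, so it is smooth. The divisor
$D_0=\{s=0\}$ is Zariski locally on $X$ the product $X\times\AA^c$, with
weights $w_e$, and $D\setminus D_0=Y\times\Gm$. Let $G$ act on $D$ by its
action on $Y$ and by $\chi$ on $s$. The functions $z'_e$ are invariant,
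so the fixed scheme is the divisor $D_0$. Therefore $D/G$ is smooth and
contains $D_0$ as a smooth divisor.

Let $W\subset D/G$ and $W_0\subset D_0$ be the open subsets on which some
function of positive weight is nonzero. Then $W$ is the punctured
spectrum of the $\cat{O}_Q$-algebra
$\cat{R}=\bigoplus_{n\geq0}(I_n\cap\cat{A}_n)$, and $W_0$ is that of the
$\cat{O}_X$-algebra $\cat{R}'=\bigoplus_{n\geq0}I_n/I_{n+1}$. The group
$\Gm$ acts freely on $W\setminus W_0=((Y\setminus\Delta)\times\Gm)/G$,
with quotient $U$. On $W_0$ the stabilizers have order less than $\ell$,
and the generic one is trivial because the weight $1$ occurs. So
$\cat{R}$ and $\cat{R}'$ are $\ell$-regular. We put $Z=\Proj_Q\cat{R}$,
so that $E=\Proj_X\cat{R}'$.

Now (1) follows from Lemma~\ref{cover}. By the same lemma, the Gysin
sequence of the smooth divisor $[W_0/\Gm]\subset[W/\Gm]$ gives (2).

For (3), note that $[D_0/\Gm]\to X\times B\Gm$ is a bundle of affine
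spaces. Its cohomology is thus $H^*(X;\ZZ_\ell)[h]$, where $h$ generates
$H^2(B\Gm;\ZZ_\ell)$. The Euler class of the zero section is a
polynomial of degree $c$ in $h$ with leading coefficient $\prod_ew_e$,
which is a unit in $\ZZ_\ell$. By the Gysin sequence of the zero section,
$H^*([W_0/\Gm];\ZZ_\ell)$ is free over $H^*(X;\ZZ_\ell)$ on
$1,h,\dots,h^{c-1}$. Finally, the whole construction is defined over a
finite extension of $K$, so types are preserved.
\end{proof}

\begin{proposition}\label{key}
Suppose that $H^*(X;\ZZ_\ell)$ is torsion-free and that $H(X)$ is split.
Let $\alpha$ be a type occurring in $H^{2i}(X)$, and put
$\beta=\alpha^\ell$. Assume that $\beta\kappa^j$ occurs in $H(X)$ for no
$j\in\ZZ$. Then $\delta_\beta(\nu([\Sym^\ell X]))>0$.
\end{proposition}

\begin{proof}
Put $\beta'=\kappa^{d\ell}/\beta$. By Poincar\'e duality, no
$\beta'\kappa^j$ occurs in $H(X)$ either. By Lemma~\ref{blowup}~(3), the
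cohomology of $E$ is torsion-free, and neither $\beta$ nor $\beta'$
occurs in any of its Tate twists. We proceed in three steps.

\emph{Step 1: two classes with intersection number $1/\ell$.}
Since $H(X)$ is split, there is a class $x\in H^{2i}(X;\Zl)$ of type
$\alpha$ that is part of a basis. By Poincar\'e duality, there is
$x'\in H^{2d-2i}(X;\Zl)$ with $\int_Xxx'=1$. Replacing $x'$ by one of its
components, which are integral, we may assume that it has type
$\kappa^d/\alpha$. The classes $x^{\otimes\ell}$ and $x'^{\otimes\ell}$
on $Y$ have types $\beta$ and $\beta'$. They are invariant under the
symmetric group because $x$ and $x'$ have even degree.

Let $\tau\colon M(S)\to M(Y)$ be the transfer of $f\pi$. We define
classes in $H^*(Q;\Ql)$ by
\[
  y=\frac{1}{\ell!}f^*\tau^*(x^{\otimes\ell}),\qquad
  y'=\frac{1}{\ell!}f^*\tau^*(x'^{\otimes\ell}).
\]
They have types $\beta$ and $\beta'$. By Proposition~\ref{motives}~(3),
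we have $\pi^*y=x^{\otimes\ell}$ and $\pi^*y'=x'^{\otimes\ell}$. Since
$\rho$ is birational and $\pi$ has degree $\ell$, we get
\begin{equation}\label{e:int}
  \int_Z\rho^*y\cdot\rho^*y'
  =\frac1\ell\int_Yx^{\otimes\ell}\cdot x'^{\otimes\ell}=\frac1\ell .
\end{equation}
Here $\int_Z$ is the isomorphism
$H^{2d\ell}(Z;\Zl)\simeq H_c^{2d\ell}(U;\Zl)\simeq\Zl$.

\emph{Step 2: the class $\rho^*y$ lies in $H(Z)_\beta^+$ but not in
$H(Z)_\beta^-$.}
Represent $x$ by a map $\Zl[-2i]\to\mathrm{R}\Gamma(X;\Zl)$. The
K\"unneth map is equivariant, and $G$ acts trivially on
$\Zl[-2i]^{\otimes\ell}$. So the $\ell$-th tensor power of this map is a
class in $H^{2i\ell}([Y/G];\Zl)$ whose pullback to $Y$ is
$x^{\otimes\ell}$; this is the Steenrod power of $x$. Let $P$ be its
restriction to the open substack $U$.

Rationally $P$ equals $y|_U$, as the two have the same pullback to
$Y\setminus\Delta$. In particular it has type $\beta$. Its boundary in
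$H^{2i\ell-1}(E;\Zl)(-1)$ therefore vanishes, because this module is
torsion-free and $\beta$ does not occur in it. By
Lemma~\ref{blowup}~(2), the class $P$ extends to a class
$\xi\in H^{2i\ell}(Z;\Zl)$. The same exact sequence shows that rational
restriction from $Z$ to $U$ is injective in type $\beta$. Hence the
component of $\xi$ of type $\beta$ is $\rho^*y$, and so
$\rho^*y\in H(Z)_\beta^+$.

In the same way, $\rho^*y'$ is the component of type $\beta'$ of an
integral class $\xi'$. The top cohomology of $Z$ has type $\beta\beta'$,
so \eqref{e:int} gives $\int_Z\rho^*y\cdot\xi'=1/\ell$. Thus $\rho^*y$
is not integral, that is, $\rho^*y\notin H(Z)_\beta^-$.

\emph{Step 3: passing to the symmetric power.}
By Proposition~\ref{motives}~(2) and Lemma~\ref{blowup}~(1), there is an
exact triangle
\[
  C(Q)\to H(Z)\oplus H(X)\to H(E)
\]
in $\Kb(\Lat)$. The type $\beta$ occurs in neither $H(X)$ nor $H(E)$.
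Hence $\rho^*\colon C(Q)\to H(Z)$ becomes a homotopy equivalence after
we apply any of the functors $(-)_\beta$, $(-)_\beta^+$ and $\Cg_\beta$.

The map $f$ has degree $(\ell-1)!$, which is invertible in $\Lambda$.
So $f^*$ exhibits $C(S)$ as a retract of $C(Q)$. Let $e$ be the
corresponding idempotent of $C(Q)$. Through the equivalences above, it
acts compatibly on the three modules
\[
  H(Z)_\beta\supset H(Z)_\beta^+\twoheadrightarrow\Cg_\beta(H(Z)).
\]
The complex $\Cg_\beta(C(S))$ has cohomology only in degree zero, where
it is the image of $e$ on $\Cg_\beta(H(Z))$. By Lemma~\ref{defect}~(2),
it remains to see that this image is nonzero. By Step~2, it is enough to
show that $e$ fixes $\rho^*y\in H(Z)_\beta$.

The composite $\tau\circ M(f\rho)\colon M(Z)\to M(Y)$ is a morphism of
Chow motives, so $C$ sends it to its realization modulo torsion. Thus
$\rho^*y$ is the image of $x^{\otimes\ell}/\ell!$ under
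\[
  H(Y)_\beta\xrightarrow{C(\tau)}H^0(C(S)_\beta)
  \xrightarrow{\ f^*\ }H^0(C(Q)_\beta)\xrightarrow{\ \rho^*\ }H(Z)_\beta .
\]
The image of $f^*$ is fixed by $e$, which completes the proof.
\end{proof}

We now let the field and the prime vary. Let $\cat{S}_k$ be the ring
obtained from $K_0(\Var_k)$ by inverting $\LL$ and $\LL^n-1$ for all
$n\geq1$. It is the Grothendieck ring of algebraic stacks with affine
stabilizers \cite{Eke}. We regard it as an algebra over
$\cat{T}=\ZZ[\LL^{\pm1},(\LL^n-1)^{-1}:n\geq1]$.

\begin{theorem}\label{main}
Let $k$ be a field, and let $X$ be a geometrically connected smooth
projective variety over $k$ whose even cohomology is non-Tate. Then no
finitely generated $\cat{T}$-subalgebra of $\cat{S}_k$ contains all the
classes $[\Sym^nX]$. In particular, no finitely generated subring of
$\cat{M}_k$ contains them all.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $p$ be its
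exponential characteristic. Suppose that all the classes lie in the
$\cat{T}$-algebra generated by the classes of varieties
$V_1,\dots,V_r$.

\emph{Choice of a Frobenius element.}
Choose a finitely generated subfield $K\subset k$ over which $X$ and the
$V_j$ are defined. In $K_0(\DM(\overline K;\ZZ[1/p]))$, each
$[M^c(V_j)]$ is an integral combination of classes of Chow motives.
These finitely many Chow motives are retracts of Tate twists of $M(V)$
for a single smooth projective variety $V$, which may be disconnected.
We arrange that $X$ is a component of $V$.

After enlarging $K$, we may assume that $V$ has a smooth projective
model over a normal finitely generated ring $A$ with fraction field $K$,
and that Definition~\ref{nontate} holds over $A$. Choose a closed point
$s$ with residue field $\FF_q$ and an eigenvalue $a$ on $H^{2i}(X)$ as
in that definition. Let $\varphi\in\Aut(\overline K/K)$ lift the
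geometric Frobenius at $s$. By smooth and proper base change and
\cite{Del}, the eigenvalues of $\varphi$ on $H^*(V;\Ql)$, for
$\ell\nmid q$, form a finite set of algebraic integers that is
independent of $\ell$.

\emph{Choice of a prime.}
Every sufficiently large prime $\ell$ has the following properties:
\begin{enumerate}
\item It is odd and prime to $q$, and $H^*(X;\ZZ_\ell)$ is torsion-free.
\item Any two distinct eigenvalues of $\varphi$ on $H^*(V;\Ql)$ differ
by a unit of $\Zl$.
\item For every eigenvalue $b$ of $\varphi$ on $H^*(X;\Ql)$ and every
$j\in\ZZ$, the number $a^\ell q^j/b$ is not a root of unity.
\end{enumerate}
Property (1) is Gabber's theorem \cite{Gab} applied to $X_{\bar s}$.
For (2), it suffices that $\ell$ divides none of the norms of the
differences. For (3), consider the quotient of
$\overline{\QQ}^\times$ by the elements having a positive power in
$q^{\ZZ}$. This group is torsion-free. The image of $a$ in it is
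nontrivial, since $|a|=q^i$ and $a/q^i$ is not a root of unity. So the
powers $a^\ell$ have distinct images, and only finitely many of these
can be images of eigenvalues $b$. We fix a prime $\ell$ with properties
(1)--(3).

\emph{The contradiction.}
By assumption, there is an identity
\begin{equation}\label{e:rel}
  u(\LL)\,[\Sym^\ell X]=F(\LL,[V_1],\dots,[V_r])
\end{equation}
in $K_0(\Var_k)$, where $F$ is a polynomial with integer coefficients
and $u$ is a product of polynomials of the forms $t$ and $t^n-1$.
It already holds over a finitely generated field $K'$ with
$K\subset K'\subset k$. The restriction map
$\Aut(\overline{K'}/K')\to\Aut(\overline K/K)$ has open image. So there
is $\sigma\in\Aut(\overline{K'}/K')$ that restricts to $\varphi^m$ for
some $m\geq1$. Let $\nu$ be the homomorphism of
Proposition~\ref{measure} for the field $\overline{K'}$ and the element
$\sigma$. On $H^*(V;\Ql)$, the generalized eigenspace of $\varphi$ with
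eigenvalue $b$ has type $[b]^m$. We also have $\kappa=[q]^m\neq1$.

By (2) and the Chinese remainder theorem, the projections onto the
generalized eigenspaces of $\varphi$ lie in $\Zl[\varphi]$. Hence $H(V)$
is split. So are $H(X)$ and the lattices of all retracts of Tate twists
of $M(V)$. By the choice of $V$, each $\nu([V_j])$ lies in
$\ZZ[\Gamma]$. Applying $\delta\circ\nu$ to \eqref{e:rel} and using
Lemma~\ref{defect}~(1), we obtain
\[
  u(\kappa)\cdot\delta(\nu([\Sym^\ell X]))=0
\]
in the domain $\RR[\Gamma]$. Since $\kappa$ has infinite order, we have
$u(\kappa)\neq0$, and so $\delta(\nu([\Sym^\ell X]))=0$. On the other
hand, (1) and (3) show that Proposition~\ref{key} applies with
$\alpha=[a]^m$. This is a contradiction.
\end{proof}

\begin{remark}
The theorem does not cover varieties whose even cohomology is Tate. Some
such restriction is needed, as curves show, but we do not decide the
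case of Enriques surfaces, for example. Nor do we decide whether
$\zeta_X$ is pointwise rational over $\cat{M}_k$ in the sense of
\cite{LL04}, that is, whether it becomes rational under every
homomorphism from $\cat{M}_k$ to a field.
\end{remark}

If $B(0)=1$ and $B(t)\zeta_X(t)$ is a polynomial, then the coefficients
of these two polynomials generate a ring that contains every coefficient
of $\zeta_X$. So Theorem~\ref{main} gives the following. Together with
Examples~\ref{ex:p} and~\ref{ex:0}, it proves the theorem stated in the
introduction.

\begin{corollary}
Let $X$ be a geometrically connected smooth projective variety over a
field $k$. If the even cohomology of $X$ is non-Tate, then $\zeta_X$ is
irrational over each of the rings $K_0(\Var_k)$, $\cat{M}_k$ and
$\cat{S}_k$.
\end{corollary}

\end{document}
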